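\documentclass[11pt]{article}
\usepackage[margin=1.25in]{geometry}
\usepackage{mathpazo}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{paralist}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\ZPP}{\mathrm{ZPP}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ranges}{\mathcal{R}}
\newcommand{\Host}{\mathcal{F}}
\def\mparagraph#1{\par\medskip\noindent\textbf{#1.}\quad}

\begin{document}
\title{The Approximation Threshold of Hitting Set\\ in Bounded VC-Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A hitting set of a set system is a set of points that meets every range.
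When the VC-dimension is a constant $d$, the method of $\eps$-nets
approximates the smallest hitting set within a factor $O(d\log\OPT)$. This
is one of the standard tools of geometric optimization, but the best ratio
attainable in polynomial time has not been determined for any $d\geq 2$.

We show that the best ratio is $(d-1+o(1))\ln\OPT$ for every fixed $d\geq2$:
a deterministic algorithm attains it, and the constant $d-1$ cannot be
lowered unless $\NP=\ZPP$. The same reduction shows that covering $m$
elements by sets that pairwise share at most one element has threshold
$\frac12\ln m$. If the sets also have size at most a large constant $t$,
then the ratio $(1-\eps)\ln t$ is $\NP$-hard. This answers two questions of
Guruswami and Sandeep, and makes the lower bound of Kumar, Arya and
Ramesh~[ICALP 2000] tight. We also obtain exact thresholds for dominating
set in biclique-free graphs and for covering points by pseudolines.
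\end{abstract}

\section{Introduction}\label{sec:intro}

For general set systems, the approximability of hitting set is known
precisely. With $m$ ranges, the greedy algorithm has ratio $\ln m+1$
\cite{johnson,lovasz}, and the ratio $(1-\eps)\ln m$ is $\NP$-hard
\cite{feige,moshkovitz,ds}. The set systems that come from geometry,
learning and sparse graphs are far from general, however. Most of them have
small VC-dimension, and for such systems Br\"onnimann and Goodrich~\cite{bg}
obtained the ratio $O(d\log(d\cdot\OPT))$, which does not depend on the
number of ranges. It is natural to ask how much of this bound is necessary.

The first nontrivial case is that of \emph{simple} systems, in which two
ranges share at most one point. These have VC-dimension at most $2$, and the
dual problem is known as \emph{set cover with intersection $1$}. Kumar, Arya
and Ramesh~\cite{kar} proved that it has no $o(\log m)$-approximation unless
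$\NP\subseteq\mathrm{ZTIME}(n^{O(\log\log n)})$. Their bound does not
identify the leading constant, and it says nothing about the dependence
on~$d$. The constant does differ from the general case: Guruswami and
Sandeep~\cite{gs} showed that the greedy algorithm has ratio
$\frac12\ln m+1$ on simple systems. They asked for the optimal ratio, and
also whether simple systems with sets of size at most $t$ admit a ratio
$c\ln t$ with $c<1$.

In this paper we answer both questions, and we find the optimal ratio in
every fixed VC-dimension. Our main tool is a reduction that places a hard
instance inside a prescribed incidence structure, using only deletions of
incidences, with a gap that is asymptotically the logarithm of the degree of
that structure.

\mparagraph{Our Model}
A \emph{set system} $(X,\Ranges)$ has a set $X$ of $n$ \emph{points} and a
family $\Ranges$ of $m$ subsets of $X$, called \emph{ranges}. Both are
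listed explicitly in the input. We write $\OPT$ for the smallest size of a
set $H\subseteq X$ that meets every range; if some range is empty, then
$\OPT=\infty$. In the \emph{dual} set cover instance the ranges are the
elements, and each point $x$ gives the set of ranges containing $x$. The two
instances have the same optimum.

The \emph{traces} on $Y\subseteq X$ are the sets $R\cap Y$ with
$R\in\Ranges$. The set $Y$ is \emph{shattered} if each of its subsets is a
trace, and the \emph{VC-dimension} is the largest size of a shattered set.
We call a system \emph{$d$-thin} if any two distinct ranges share fewer than
$d$ points. A $d$-thin system has VC-dimension at most $d$, because in a
shattered set of size $d+1$ any $d$ points lie in two distinct ranges. The
$2$-thin systems are the simple ones, and their duals are simple too.

Let $\rho$ be a function of the instance, such as $\ln\OPT$. We say that a
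problem has \emph{threshold} $\rho$ if both of the following hold.
\begin{enumerate}[(i)]
\item A deterministic polynomial-time algorithm has ratio $\rho+o(\rho)+O(1)$.
\item For no constant $\eps>0$ does a polynomial-time algorithm have ratio
$(1-\eps)\rho+O(1)$, unless $\NP=\ZPP$.
\end{enumerate}
Throughout, $d\geq2$ is a constant, and $[D]=\{1,\ldots,D\}$.

\mparagraph{Our results}
We prove the following.

\medskip
(I) Hitting set in VC-dimension $d$ has no polynomial-time
$(d-1-\eps)\ln\OPT$-approximation unless $\NP=\ZPP$. This holds already for
$d$-thin systems, and with $\ln n$ in place of $\ln\OPT$. In terms of the
number of ranges, the excluded ratio is $(1-\frac1d-\eps)\ln m$. This is our
main result (Section~\ref{sec:hard}).

\medskip
(II) For every $\eps>0$ and every sufficiently large constant $t$, set cover
with intersection $1$ and sets of size at most $t$ is $\NP$-hard to
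approximate within $(1-\eps)\ln t$. This reduction is deterministic, and it
answers the second question of \cite{gs} in the negative
(Section~\ref{sec:bounded}).

\medskip
(III) The bounds in (I) are matched by a deterministic algorithm, which is a
short combination of standard tools. So hitting set in VC-dimension $d$ has
thresholds $(d-1)\ln\OPT$ and $(1-\frac1d)\ln m$ (Section~\ref{sec:alg}).

\medskip
(IV) Set cover with intersection $1$ has threshold $\frac12\ln m$, which
answers the first question of \cite{gs}. So does covering $m$ points by
pseudolines. For $r\geq d$, dominating set in graphs with no $K_{d,r}$
subgraph has threshold $(1-\frac1d)\ln|V|$. For set cover in VC-dimension
$v\geq 2$, the best ratio is $\Theta(2^v)\ln\OPT$ unless $\NP=\ZPP$
(Section~\ref{sec:apps}).

\section{The Ratio $(d-1-\eps)\ln\OPT$ is Hard}\label{sec:hard}

The reduction has two steps. We first turn a Label Cover instance into a
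\emph{distribution} of ranges over a small point set, with no restriction on
the VC-dimension. We then replace each point by a long column of points, and
draw one sample from the distribution along the graph of each polynomial of
degree less than $d$.

\subsection{A distribution of ranges}

A \emph{Label Cover} instance $G$ consists of a bipartite multigraph
$(U,V,E)$, an alphabet $\Sigma$, and a map $\pi_e:\Sigma\to\Sigma$, possibly
partial, for each edge $e$. We write $u(e)\in U$ and $v(e)\in V$ for the
endpoints of $e$. A labeling $\sigma:U\cup V\to\Sigma$ satisfies $e$ if
$\pi_e(\sigma(u(e)))=\sigma(v(e))$, and $\val(G)$ is the largest fraction of
edges satisfied by one labeling. Set
\[
  k=|E|,\qquad P=E\times\Sigma,\qquad s=|P|.
\]
We use two known hardness results.

\begin{theorem}\label{thm:lc}
\begin{enumerate}[(i)]
\item \textup{(Dinur and Steurer~\cite{ds}, building on \cite{mr}.)} It is
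$\NP$-hard to distinguish $\val(G)=1$ from
$\val(G)\leq(\ln s)^{-3}$.\footnote{The result in \cite{ds} gives soundness
$(\log N)^{-c}$, for any constant $c$, on instances of size $N$ with at most
$N$ labels. Take $c=4$. If the edges have weights summing to $1$, replace an
edge of weight $w$ by $\lfloor N^2w\rfloor$ parallel edges. This preserves
value $1$ and at most doubles the value.}
\item \textup{(The PCP theorem \cite{as,almss} and parallel
repetition~\cite{raz}; see \cite{feige}.)} There is a constant $c_0$ such
that, for every fixed $\gamma\in(0,\frac12]$, it is $\NP$-hard to
distinguish $\val(G)=1$ from $\val(G)\leq\gamma$ on instances whose alphabet
size and maximum degree are at most $\gamma^{-c_0}$.
\end{enumerate}
\end{theorem}

Instances with bounded $s$ can be solved directly, so we assume that $s$ is
large. Fix a constant $\eta\in(0,\frac14]$ with $1/\eta$ an integer, and set
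\[
  D=1+2/\eta,\qquad C=(D+1)^5 .
\]
We generate a random set $R\subseteq P$ as follows. The construction is a
randomized form of the partition gadgets of \cite{ly,feige,moshkovitz}.
\begin{enumerate}[(i)]
\item Choose $v\in V$ with probability $\deg(v)/k$, and choose edges
$e_1,\ldots,e_D$ at $v$ uniformly and independently.
\item For each $i\in[D]$, independently choose a uniform edge $c_i$ at
$u(e_i)$.
\item Choose a uniformly random map $\varphi:\Sigma\to[D]$.
\end{enumerate}
We call $\omega=(e_1,c_1,\ldots,e_D,c_D)$ the \emph{type} of the sample, and
we let
\[
  R=R(\omega,\varphi)=
  \{(c_i,a)\mid i\in[D],\ a\in\Sigma,\ \varphi(\pi_{e_i}(a))=i\}.
\]
A label $a$ with $\pi_{e_i}(a)$ undefined does not meet the condition. The
edges at a vertex $u\in U$ act as $\deg(u)$ copies of $u$. Each $e_i$ is
uniform on $E$, and hence so is each $c_i$.

\begin{lemma}\label{lem:base}
\begin{enumerate}[(i)]
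\item If $\val(G)=1$, then some $T\subseteq P$ of size $k$ meets every set
$R(\omega,\varphi)$.
\item Let $g\geq1$ and $\val(G)\leq1/(Cg^2)$. Then every $T\subseteq P$ with
$|T|\leq gk$ satisfies
\[
  \Pr[R\cap T=\emptyset]\geq e^{-(1+\eta)g}/C .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\sigma$ satisfy all edges, and let
$T=\{(c,\sigma(u(c)))\mid c\in E\}$. Given a sample, put
$i=\varphi(\sigma(v))$ and $a=\sigma(u(e_i))$. Then
$\pi_{e_i}(a)=\sigma(v)$ and $u(c_i)=u(e_i)$, so $(c_i,a)\in R\cap T$.

(ii) Let $L_c=\{a\mid(c,a)\in T\}$, let $Y=\sum_i|L_{c_i}|$, and let
$\ell=(D+1)g$. Since $\E Y=D|T|/k\leq Dg$, Markov's inequality gives
$\Pr[Y\leq\ell]\geq1/(D+1)$. Write $M_i=\pi_{e_i}(L_{c_i})$. We claim that
for $i\neq j$,
\begin{equation}\label{eq:collide}
  \Pr\bigl[\,|L_{c_i}|\leq\ell,\ |L_{c_j}|\leq\ell,\
  M_i\cap M_j\neq\emptyset\,\bigr]\leq\ell^2\,\val(G).
\end{equation}
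To see this, label the vertices independently at random. A vertex $u\in U$
picks a uniform edge $c$ at $u$ and takes a uniform label from $L_c$. A
vertex $v\in V$ picks a uniform edge $e'$ at $v$, a uniform edge $c'$ at
$u(e')$, and a uniform $b\in L_{c'}$, and takes the label $\pi_{e'}(b)$. If
a list is empty or the image is undefined, the label is arbitrary. For a
uniform edge $e$, together with the choices made at its two endpoints, the
tuple $(e,c,e',c')$ has the same distribution as $(e_i,c_i,e_j,c_j)$. Given
any tuple in the event of \eqref{eq:collide}, the edge $e$ is satisfied with
probability at least $\ell^{-2}$. The expected fraction of satisfied edges
is at most $\val(G)$, and \eqref{eq:collide} follows.

Therefore, with probability at least
\[
  \frac1{D+1}-\binom D2\frac{\ell^2}{Cg^2}\geq\frac1{2(D+1)}\geq\frac1C ,
\]
the type is such that $Y\leq\ell$ and the sets $M_i$ are pairwise disjoint.
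Fix such a type. The set $R$ misses $T$ exactly when $\varphi(b)\neq i$ for
all $i$ and all $b\in M_i$. These are at most $\ell$ conditions on distinct
values of $\varphi$, so they all hold with probability at least
\[
  (1-1/D)^{\ell}\geq e^{-\ell/(D-1)}=e^{-(1+\eta)g}. \qedhere
\]
\end{proof}

\subsection{Lifting to a host}

Let $Q$ be a set of size $q$. A \emph{host} is a finite indexed family
$\Host$ of maps $f:P\to Q$ such that, for a uniformly chosen $f\in\Host$,
\[
  \Pr[f(p)=y]\leq(1+\eta)/q\qquad\text{for all }p\in P,\ y\in Q .
\]
No independence between different values of $f$ is required. The new point
set is $X=P\times Q$, so $n=sq$. We call $\{p\}\times Q$ the \emph{column} of
$p$. The \emph{lift} of $R\subseteq P$ along $f$ is
\[
  R^f=\{(p,f(p))\mid p\in R\}.
\]
For a parameter $g\geq1$, define
\begin{equation}\label{eq:params}
  K=kq,\qquad h=\frac{g}{(1+\eta)^2},\qquad
  \mu=\frac{\eta}{2C}\,e^{-(1+\eta)g}.
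\end{equation}

\begin{lemma}\label{lem:lift}
\begin{enumerate}[(i)]
\item If $\val(G)=1$, then some $H\subseteq X$ of size $K$ meets every lift
of every set $R(\omega,\varphi)$.
\item Let $\val(G)\leq1/(Cg^2)$, and let $f\in\Host$ be uniform and
independent of $R$. Then every $H\subseteq X$ with $|H|\leq hK$ satisfies
$\Pr[R^f\cap H=\emptyset]\geq\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), take $H=T\times Q$ with $T$ as in Lemma~\ref{lem:base}(i).

For (ii), let $T_f=\{p\mid(p,f(p))\in H\}$. The lift $R^f$ misses $H$ if and
only if $R$ misses $T_f$. By the definition of a host,
\[
  \E|T_f|\leq(1+\eta)|H|/q\leq gk/(1+\eta).
\]
By Markov's inequality, $|T_f|\leq gk$ with probability at least
$\eta/(1+\eta)\geq\eta/2$. Apply Lemma~\ref{lem:base}(ii) to each such
$T_f$.
\end{proof}

Now draw an independent copy $R_f$ of $R$ for each $f\in\Host$, and let
$\Ranges=\{(R_f)^f\mid f\in\Host\}$. We call $(X,\Ranges)$ the \emph{sampled
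system}. Each member of the host is used just once, so the ranges inherit
any bound on the intersections of the graphs of the maps in $\Host$.

\begin{lemma}\label{lem:sample}
If $\val(G)=1$, then the sampled system always has $\OPT\leq K$. If
$\val(G)\leq1/(Cg^2)$ and $\mu|\Host|\geq2n$, then it has $\OPT>hK$ with
probability at least $1-e^{-n}$.
\end{lemma}

\begin{proof}
The first statement is Lemma~\ref{lem:lift}(i). For the second, fix $H$ with
$|H|\leq hK$, and let $\mu_f$ be the probability that $(R_f)^f$ misses $H$.
Lemma~\ref{lem:lift}(ii) gives $\sum_f\mu_f\geq\mu|\Host|\geq2n$. By
independence, $H$ is a hitting set with probability
$\prod_f(1-\mu_f)\leq e^{-2n}$. There are at most $2^n$ choices of $H$.
\end{proof}

\mparagraph{Choosing the host}
Let $G$ be an instance from Theorem~\ref{thm:lc}(i). Take a prime $q$ with
$s^{1/\eta}\leq q\leq2s^{1/\eta}$, let $Q=\F_q$, and identify $P$ with a
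subset of $\F_q$. Let $\Host$ consist of the $q^d$ polynomials of degree
less than $d$. Each value $f(p)$ is uniform, so $\Host$ is a host.

\begin{lemma}\label{lem:gap}
Let $\eps>0$, and let $\eta$ be small enough in terms of $d$ and $\eps$. The
sampled system for this host can be generated in randomized polynomial time.
It is $d$-thin and has at most $q^d\leq n^d$ ranges. Moreover,
\begin{enumerate}[(i)]
\item if $\val(G)=1$, then always $\OPT\leq K$;
\item if $\val(G)\leq(\ln s)^{-3}$, then $\OPT>(d-1-\eps)K\ln n$ with
probability at least $1-e^{-n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We draw $q^d=s^{O(1)}$ samples. Two distinct polynomials in $\Host$ agree on
fewer than $d$ arguments, so the system is $d$-thin. Choose $g$ so that
\[
  (1+\eta)g=(d-1-2\eta)\ln q .
\]
Then $g=\Theta(\ln s)$. For large $s$ we thus have $g\geq1$ and
$(\ln s)^{-3}\leq1/(Cg^2)$. Since $n=sq\leq q^{1+\eta}$, we also have
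\[
  \mu|\Host|=\frac{\eta}{2C}\,q^{1+2\eta}\geq2n .
\]
So Lemma~\ref{lem:sample} applies, with
\[
  h=\frac{d-1-2\eta}{(1+\eta)^3}\ln q
   \geq\frac{d-1-2\eta}{(1+\eta)^4}\ln n\geq(d-1-\eps)\ln n . \qedhere
\]
\end{proof}

\begin{theorem}\label{thm:hard}
Let $d\geq2$ and $\eps\in(0,\frac12)$ be fixed. Unless $\NP=\ZPP$, no
polynomial-time algorithm for hitting set in $d$-thin systems has any of the
ratios
\[
  (d-1-\eps)\ln n,\qquad(d-1-\eps)\ln\OPT,\qquad
  \Bigl(1-\frac1d-\eps\Bigr)\ln m,
\]
even up to an additive constant. In particular, this holds for hitting set
in VC-dimension at most $d$.
\end{theorem}

\begin{proof}
Generate the system of Lemma~\ref{lem:gap} with $\eps/2$ in place of $\eps$.
If a range is empty, then $\val(G)\neq1$ and we reject. Otherwise
$\OPT\leq n$ and $m\leq n^d$, so each of the three ratios is at most
$(d-1-\eps)\ln n$. Run the algorithm, and accept if its output has size at
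most $(d-1-\eps/2)K\ln n$. For large $n$, we always accept when $\val(G)=1$,
and we reject with high probability when $\val(G)\leq(\ln s)^{-3}$. Hence
$\NP\subseteq\mathrm{coRP}$. This gives
$\mathrm{coNP}\subseteq\mathrm{RP}\subseteq\NP$, so
$\NP=\mathrm{coNP}=\mathrm{RP}=\ZPP$.
\end{proof}

The same proof excludes bounded-error randomized algorithms unless
$\NP\subseteq\mathrm{BPP}$.

\section{Sets of Bounded Size}\label{sec:bounded}

In this section we treat simple systems in which each point lies in at most
$t$ ranges, for a large constant $t$. Their duals are the instances of set
cover with intersection $1$ and sets of size at most $t$. The columns now
have constant length, so each line of the host must be used many times. In
return, all the random choices can be replaced by one table of constant
size.

Take a prime $q$ with $t/2\leq q\leq t$, and choose $g$ so that
$(1+\eta)g=(1-\eta)\ln q$. Then \eqref{eq:params} reads
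\[
  h=\frac{1-\eta}{(1+\eta)^3}\ln q,\qquad \mu=\frac{\eta}{2C}\,q^{\eta-1}.
\]
Let $G$ be an instance from Theorem~\ref{thm:lc}(ii) with $\gamma=1/(Cg^2)$.
Its alphabet size and degrees are at most
$\Delta=\lceil\gamma^{-c_0}\rceil=(\ln q)^{O(1)}$.

\mparagraph{Two colorings}
For a type $\omega$, let $P_\omega=\{c_1,\ldots,c_D\}\times\Sigma$, so that
$R(\omega,\varphi)\subseteq P_\omega$. A given edge occurs among the $c_i$
in at most $b=D\Delta^{2D}$ types. Indeed, once its position $i$ is chosen,
there are at most $\Delta$ choices for $e_i$, then for each other $e_j$, and
then for each other $c_j$. For large $q$, greedy coloring therefore gives
\begin{enumerate}[(i)]
\item a color $\kappa(\omega)\in[\chi]$ for each type, where $\chi=Db$, such
that distinct types with $P_\omega\cap P_{\omega'}\neq\emptyset$ have
distinct colors; and
\item a value $x_p\in\F_q$ for each $p\in P$, such that $p\mapsto x_p$ is
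injective on each $P_\omega$. Here we use $bD\Delta\leq q$.
\end{enumerate}
The host consists of the maps $p\mapsto f(x_p)$, indexed by the $q^2$
polynomials $f$ over $\F_q$ of degree at most $1$. Thus
$R^f=\{(p,f(x_p))\mid p\in R\}$.

\mparagraph{The table}
A \emph{table} assigns to each $f$ a color $\kappa_f\in[\chi]$ and a map
$\varphi_f:\Sigma\to[D]$. For a type $\omega$ and a set $H\subseteq X$, let
\[
  W(\omega,H)=\{(f,\varphi)\mid R(\omega,\varphi)^f\cap H=\emptyset\}.
\]
The \emph{density} of this set is the fraction of all pairs $(f,\varphi)$
that it contains.

\begin{lemma}\label{lem:table}
For large $t$ there is a table, depending only on $q$, $\eta$ and $\Sigma$,
with the following property. Whenever $W(\omega,H)$ has density at least
$\mu$ and $j\in[\chi]$, some $f$ has $\kappa_f=j$ and
$(f,\varphi_f)\in W(\omega,H)$.
\end{lemma}

\begin{proof}
The set $W(\omega,H)$ is determined by three items for each
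$(i,a)\in[D]\times\Sigma$. With $p=(c_i,a)$, they are the label
$\pi_{e_i}(a)$ (or the fact that it is undefined), the value $x_p$, and the
set $\{y\mid(p,y)\in H\}$. Hence, over all instances $G$, the number of
possible sets $W$ is at most
\[
  \bigl((\Delta+1)\,q\,2^q\bigr)^{D\Delta}\leq e^{qD\Delta}.
\]
Choose all entries of the table uniformly and independently. Fix a color $j$
and a set $W$ of density at least $\mu$. The events ``$\kappa_f=j$ and
$(f,\varphi_f)\in W$'' are independent, and their probabilities sum to at
least $\mu q^2/\chi$. So the table fails with probability at most
\[
  \chi\exp\Bigl(qD\Delta-\frac{\eta}{2C\chi}\,q^{1+\eta}\Bigr).
\]
Since $\Delta$ and $\chi$ are $(\ln q)^{O(1)}$, this is less than $1$ for
large $q$.
\end{proof}

\begin{theorem}\label{thm:bounded}
For every $\eps>0$ there is $t_0$ such that, for every fixed $t\geq t_0$,
set cover with intersection $1$ and sets of size at most $t$ is $\NP$-hard
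to approximate within $(1-\eps)\ln t$.
\end{theorem}

\begin{proof}
Fix a table as in Lemma~\ref{lem:table}; it has constant size. For every
pair $(\omega,f)$ with $\kappa_f=\kappa(\omega)$, create the range
$R(\omega,\varphi_f)^f$. There are at most $bk$ types, so this takes
deterministic polynomial time.

Suppose that the point $(p,y)$ lies in the range of $(\omega,f)$. Then
$f(x_p)=y$ and $p\in P_\omega$. The types with $p\in P_\omega$ have distinct
colors, so $p$ and $f$ determine $\omega$. It follows that each point lies
in at most $q\leq t$ ranges. Two distinct points of one range belong to
distinct columns $p,p'\in P_\omega$, so $x_p\neq x_{p'}$. The two points
therefore determine $f$, and then $\omega$. Thus the dual instance has
intersection $1$ and sets of size at most $t$.

If $\val(G)=1$, then $\OPT\leq K$ by Lemma~\ref{lem:lift}(i). Now let
$\val(G)\leq\gamma$ and $|H|\leq hK$. By Lemma~\ref{lem:lift}(ii), the
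expected density of $W(\omega,H)$ for a random type is at least $\mu$. Fix a
type $\omega$ for which the density is at least $\mu$.
Lemma~\ref{lem:table} with $j=\kappa(\omega)$ gives a range that misses $H$.
Hence $\OPT>hK$. Finally, $h\geq(1-\eps)\ln t$ when $\eta$ is small and $t$
is large.
\end{proof}

The greedy algorithm has ratio $\ln t+1$ for sets of size at most $t$
\cite{johnson,lovasz}, so the leading constant in Theorem~\ref{thm:bounded}
is optimal.

\section{A Matching Approximation Algorithm}\label{sec:alg}

We now show that the constants in Theorem~\ref{thm:hard} can be attained. We
assume only that, for some constant $c\geq1$,
\begin{equation}\label{eq:shatter}
  \text{every nonempty }Y\subseteq X\text{ has at most }c|Y|^d\text{ traces}.
\end{equation}
By Sauer's lemma~\cite{sauer}, a system of VC-dimension at most $d$ has at
most $\sum_{i\leq d}\binom{|Y|}{i}$ traces on $Y$, so it satisfies
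\eqref{eq:shatter}. We may assume that $m\geq1$ and that no range is empty.

Let $x$ be an optimal solution of the linear program that minimizes
$\sum_{p\in X}x_p$ subject to $x\geq0$ and $\sum_{p\in R}x_p\geq1$ for all
$R\in\Ranges$. Its value $\tau$ satisfies $1\leq\tau\leq\OPT\leq m$, and the
distribution $x/\tau$ gives every range measure at least $1/\tau$. The plan
is to shrink the support of this distribution to about $\tau$ points. Then
only about $\tau^d$ traces remain, and the greedy algorithm pays a factor of
about $\ln(\tau^d/\tau)$. The two lemmas below are standard; see
\cite{lovasz} for the first argument and \cite{raghavan,young} for the
second. In both, $\mathcal S$ is a family of subsets of a finite set, and
some probability distribution gives every member of $\mathcal S$ measure at
least $\rho>0$.

\begin{lemma}\label{lem:greedy}
If $|\mathcal S|\leq M$ and $1\leq\tau\leq M$, then the greedy algorithm
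hits $\mathcal S$ with at most $\rho^{-1}\ln(M/\tau)+\tau+1$ points.
\end{lemma}

\begin{proof}
By averaging, each step hits at least a $\rho$ fraction of the remaining
sets. After $\lceil\rho^{-1}\ln(M/\tau)\rceil$ steps at most $\tau$ sets
remain, and each further step hits at least one of them.
\end{proof}

\begin{lemma}\label{lem:thin}
Let $\lambda\geq2$ and $N\geq\lambda^3/\rho$ be integers, and let
$|\mathcal S|\leq e^\lambda$. In time polynomial in $N$ and the input size,
we can compute a multiset $A$ of $N$ points such that
$|A\cap S|\geq(1-1/\lambda)^2\rho N$ for all $S\in\mathcal S$, counting
multiplicities.
\end{lemma}

\begin{proof}
Let $\delta=1/\lambda$ and $\Phi(A)=\sum_{S}(1-\delta)^{|A\cap S|}$. Start
with $A=\emptyset$, and $N$ times add the point that makes $\Phi$ smallest.
Adding a random point multiplies $\Phi$ by at most $1-\delta\rho$ in
expectation, so the best point does at least as well. Since
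$\lambda\leq\delta^2\rho N$, at the end every $S$ satisfies
\[
  (1-\delta)^{|A\cap S|}\leq e^{\lambda-\delta\rho N}
  \leq e^{-\delta(1-\delta)\rho N}.
\]
The claim follows from $\ln\frac1{1-\delta}\leq\frac{\delta}{1-\delta}$.
\end{proof}

Let $\textsc{Sparsify}(\mathcal S,\lambda,N)$ denote the procedure of
Lemma~\ref{lem:thin}. One call leaves a dependence on $\log m$, which we
remove by repeating it, as in deterministic constructions of
$\eps$-approximations~\cite{matousek}. Choose an integer
$\lambda_0=\Theta(\ln2\tau)$ so large that $\lambda_0\geq8$ and
\begin{equation}\label{eq:lambda}
  c\,(3\tau\lambda^3)^d\leq e^{\lambda/2}\qquad
  \text{for all }\lambda\geq\lambda_0 .
\end{equation}
Set $\lambda_j=2^j\lambda_0$ and $N_j=\lceil2\tau\lambda_j^3\rceil$. The
steps are listed in Algorithm~\ref{alg:hs}.

\begin{algorithm}[ht]
\caption{\textsc{VC\_Hitting\_Set}}\label{alg:hs}
Input: a set system $(X,\Ranges)$ that satisfies \eqref{eq:shatter}.\\
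Output: a hitting set.
\begin{algorithmic}[1]
\State Solve the linear program to obtain $\tau$
\State $J:=$ the least $j\geq0$ with $e^{\lambda_j}\geq m$
\State $\mathcal S:=\Ranges$
\For{$j=J,J-1,\ldots,0$}
  \State $A:=\textsc{Sparsify}(\mathcal S,\lambda_j,N_j)$
  \State $\mathcal S:=$ the distinct traces of $\Ranges$ on the support of $A$
\EndFor
\State Return the smaller of $\textsc{Greedy}(\mathcal S)$ and
$\textsc{Greedy}(\Ranges)$
\end{algorithmic}
\end{algorithm}

\mparagraph{Analysis}
We claim that at the start of round $j$ we have
$|\mathcal S|\leq e^{\lambda_j}$, and that some distribution gives every
member of $\mathcal S$ measure at least
\[
  \rho_j=\frac1\tau\prod_{i=j+1}^{J}\Bigl(1-\frac1{\lambda_i}\Bigr)^2
  \geq\frac{1-4/\lambda_0}{\tau}\geq\frac1{2\tau}.
\]
This is true for $j=J$. If it is true for $j$, then
$N_j\geq\lambda_j^3/\rho_j$, so Lemma~\ref{lem:thin} applies. The uniform
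distribution on the multiset $A$ then gives every new trace measure at least
$\rho_{j-1}$. By \eqref{eq:shatter} and \eqref{eq:lambda}, the number of new
traces is at most $cN_j^d\leq e^{\lambda_j/2}$. This proves the claim. Since
$\lambda_J=O(\ln2m)$, the running time is polynomial.

After the last round, $\mathcal S$ has at most
$M=cN_0^d\leq e^{\lambda_0/2}$ members, and each has measure at least
$\rho=(1-4/\lambda_0)/\tau$. We have $\rho^{-1}\leq\tau(1+8/\lambda_0)$. By
Lemma~\ref{lem:greedy},
\[
  |\textsc{Greedy}(\mathcal S)|\leq\tau\bigl(\ln(M/\tau)+6\bigr)
  \leq\tau\bigl((d-1)\ln\tau+O(\ln\ln4\tau)\bigr).
\]
The same lemma gives $|\textsc{Greedy}(\Ranges)|\leq\tau(\ln m-\ln\tau+2)$.
If we average these two bounds with weights $\frac1d$ and $1-\frac1d$, the
terms in $\ln\tau$ cancel. Together with Theorem~\ref{thm:hard}, this proves
the next theorem.

\begin{theorem}\label{thm:alg}
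On set systems that satisfy \eqref{eq:shatter}, Algorithm~\ref{alg:hs} runs
in deterministic polynomial time and has ratio at most
\[
  \min\Bigl\{(d-1)\ln\OPT,\ \Bigl(1-\frac1d\Bigr)\ln m\Bigr\}
  +O\bigl(\ln\ln(4\,\OPT)\bigr).
\]
Consequently, for every fixed $d\geq2$, hitting set in VC-dimension at most
$d$ has thresholds $(d-1)\ln\OPT$ and $(1-\frac1d)\ln m$.
\end{theorem}

\section{Applications}\label{sec:apps}

\mparagraph{Intersection 1}
Apply Theorem~\ref{thm:hard} with $d=2$ and pass to the dual. The upper
bound is Theorem~\ref{thm:alg}, or the greedy bound of \cite{gs}.

\begin{corollary}\label{cor:simple}
Set cover with intersection $1$ on $m$ elements has threshold
$\frac12\ln m$.
\end{corollary}

\mparagraph{Pseudolines}
A family of \emph{pseudolines} is a family of graphs of continuous
piecewise-linear functions on $\mathbb R$, any two of which meet exactly
once and cross there. With a host of integer lines, the hard instances can
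be drawn in the plane. The construction is given in
Appendix~\ref{app:pseudo}.

\begin{corollary}\label{cor:pseudo}
Covering $m$ points in the plane by the fewest members of a given family of
pseudolines has threshold $\frac12\ln m$.
\end{corollary}

\mparagraph{Dominating set}
A dominating set of a graph is a hitting set of its closed neighborhoods.
The case $d=r=2$ of the next result concerns graphs with no $4$-cycle.

\begin{corollary}\label{cor:dom}
For fixed $r\geq d\geq2$, dominating set in graphs with vertex set $V$ and
no $K_{d,r}$ subgraph has thresholds $(d-1)\ln\OPT$ and
$(1-\frac1d)\ln|V|$. The lower bounds hold for bipartite graphs.
\end{corollary}

\begin{proof}
Let $Y$ be a set of $N\geq1$ vertices. The vertices of $Y$ give at most $N$
traces on $Y$. The other vertices with fewer than $d$ neighbors in $Y$ give
at most $dN^{d-1}$ traces. At most $(r-1)\binom Nd$ vertices outside $Y$
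have $d$ or more neighbors in $Y$. So \eqref{eq:shatter} holds, and
Theorem~\ref{thm:alg} gives the upper bounds.

For the lower bounds, take the system of Lemma~\ref{lem:gap}, rejecting as
before if a range is empty. Form the bipartite incidence graph that has $X$
on one side, and the ranges together with the $s$ columns on the other. The
columns are disjoint, and a column meets a range in at most one point. So
any two vertices of the second side have fewer than $d$ common neighbors,
and the graph has no $K_{d,d}$. It has at most $sq+q^d+s\leq n^d$ vertices.

A hitting set together with the column vertices is a dominating set.
Conversely, a dominating set yields a hitting set that is no larger: discard
its column vertices, and replace each of its range vertices by a point of
that range. So the two optima differ by at most $s=o(K)$, and the domination
number is at most $n$ because $X$ is a dominating set. The proof of
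Theorem~\ref{thm:hard} now applies.
\end{proof}

\mparagraph{Set cover in bounded VC-dimension}
Suppose that the sets of a set cover instance have VC-dimension $v$ as a
system on the elements. The equivalent hitting set instance then has
VC-dimension at most $2^{v+1}-1$, by a theorem of Assouad~\cite{assouad}.
The resulting exponential factor in the ratio is unavoidable.

\begin{corollary}\label{cor:dual}
For fixed $v\geq2$, set cover in VC-dimension at most $v$ can be
approximated within $(2^{v+1}-2+o(1))\ln\OPT+O(1)$ in polynomial time.
Unless $\NP=\ZPP$, it cannot be approximated within
$(2^{v-1}-1-\eps)\ln\OPT+O(1)$ for any $\eps>0$.
\end{corollary}

\begin{proof}
The upper bound follows from Theorem~\ref{thm:alg}. For the lower bound,
apply Theorem~\ref{thm:hard} with $d=2^{v-1}$. In the dual of a $d$-thin
system, two elements lie together in fewer than $d$ sets. If $v+1$ elements
were shattered, two of them would lie together in at least $2^{v-1}=d$ sets.
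So the dual has VC-dimension at most $v$.
\end{proof}

\section{Related Work}\label{sec:related}

Logarithmic hardness for general set cover is due to Lund and
Yannakakis~\cite{ly}, and the constant $1$ is due to Feige~\cite{feige}. The
assumption was weakened to $\mathrm P\neq\NP$ by
Moshkovitz~\cite{moshkovitz} and Dinur and Steurer~\cite{ds}.
Lemma~\ref{lem:base} adapts the gadget and the list-decoding argument of
these papers. Trevisan~\cite{trevisan} proved hardness $\ln t-O(\ln\ln t)$
for sets of size $t$, with no restriction on their intersections.

The closest earlier results are those of Kumar, Arya and Ramesh~\cite{kar}
and of Guruswami and Sandeep~\cite{gs}, described in the introduction. The
idea of making many copies of each point and using randomness to keep the
intersections small comes from this line of work. Guruswami and Sandeep also
showed that vertex cover in uniform hypergraphs stays hard on simple
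instances. The union bound in Lemma~\ref{lem:sample} is in the style of the
random lower bounds for $\eps$-nets~\cite{kpw}, and graphs of low-degree
polynomials are a standard source of sets with small
intersections~\cite{nw}. We obtain the exact constant by attaching one
independent sample to each member of an extremal host. The gap is then
governed by the number of ranges per point, and all other losses are of
lower order.

Haussler and Welzl~\cite{hw} introduced $\eps$-nets, and
Clarkson~\cite{clarkson} and Br\"onnimann and Goodrich~\cite{bg} turned them
into approximation algorithms. Even, Rawitz and Shahar~\cite{ers} gave the
linear programming form of the method. Combined with the nets of Koml\'os,
Pach and Woeginger~\cite{kpw}, it yields the ratio $(d+o(1))\ln\OPT$. Nets
of size $\Omega(\frac1\eps\log\frac1\eps)$ are needed even for geometric
ranges, as shown by Pach and Tardos~\cite{pt} and, for lines in the plane,
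by Hoshen and Samotij~\cite{hs}. Such bounds limit the rounding of one
linear program, whereas ours apply to all polynomial-time algorithms.

Bringmann, Kozma, Moran and Narayanaswamy~\cite{bkmn} studied the exact and
parameterized complexity of hitting set in low VC-dimension.
Siebertz~\cite{siebertz} gave an $O(r^2\log\OPT)$-approximation for
dominating set in $K_{r,r}$-free graphs. He also derived from \cite{kar} a
conditional lower bound of order $\log|V|/\log\log|V|$ for $K_{3,3}$-free
graphs.

\section{Conclusion}\label{sec:concl}

We determined the approximation threshold of hitting set in every fixed
VC-dimension $d\geq2$. The same reduction gave the thresholds of set cover
with intersection $1$, with or without a bound on the set size, and of
dominating set in biclique-free graphs.

Some questions are left open by this work. Except for
Theorem~\ref{thm:bounded}, our reductions are randomized. Do the same bounds
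hold assuming only $\mathrm P\neq\NP$? Kumar, Arya and Ramesh already raised
the problem of derandomizing their reduction. Next, our ranges are subsets
of the host curves, so Corollary~\ref{cor:pseudo} does not give the constant
$\frac12$ for straight lines. Finally, the two bounds in
Corollary~\ref{cor:dual} differ by a factor that tends to $4$ as $v$ grows.

\appendix

\section{Drawing the Instances with Pseudolines}\label{app:pseudo}

We prove Corollary~\ref{cor:pseudo}. Two pseudolines share only one point,
so the upper bound follows from Corollary~\ref{cor:simple}.

\mparagraph{Construction}
Let $G$ be an instance from Theorem~\ref{thm:lc}(i), and identify $P$ with
$[s]$. Set
\[
  A=s^{1/\eta},\qquad B=sA/\eta,\qquad q=sA+B=(1+\eta)B,\qquad Q=[q].
\]
Let $\Host$ consist of the maps $p\mapsto ap+b$ with $(a,b)\in[A]\times[B]$.
For fixed $p$, $y$ and $a$, at most one $b$ has $ap+b=y$. So
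$\Pr[f(p)=y]\leq1/B=(1+\eta)/q$, and $\Host$ is a host. Choose $g$ so that
$(1+\eta)g=(1-2\eta)\ln A$. For large $s$ we have $g\geq1$ and
$(\ln s)^{-3}\leq1/(Cg^2)$, and also
\[
  \mu|\Host|=\frac{\eta}{2C}\,s^2B\geq2sq=2n .
\]
Hence Lemma~\ref{lem:sample} applies.

Write $R_{a,b}$ for the sample attached to $(a,b)$, and consider the dual
instance with one element for each pair $(a,b)$. It has
$m=AB\leq A^{2+2\eta}$ elements, so the gap is
\[
  h=\frac{1-2\eta}{(1+\eta)^3}\ln A\geq\frac{1-2\eta}{2(1+\eta)^4}\ln m .
\]
The coefficient tends to $\frac12$ as $\eta\to0$. We regard the elements as
the grid points $[A]\times[B]$ in the plane. The set that belongs to
$(p,y)\in X$ is
\[
  S_{p,y}=\{(a,b)\in[A]\times[B]\mid b=y-pa,\ p\in R_{a,b}\}.
\]
The next lemma, together with the argument of Theorem~\ref{thm:hard},
completes the proof.

\begin{lemma}
In polynomial time we can compute pseudolines $\Gamma_{p,y}$, for
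$(p,y)\in X$, such that $\Gamma_{p,y}$ meets $[A]\times[B]$ exactly in
$S_{p,y}$.
\end{lemma}

\begin{proof}
We first define the curves at the integers $a\leq q+1$. The height of
$\Gamma_{p,y}$ at $a$ is $y-pa$, raised by $\frac12$ if $a\in[A]$ and
$(a,y-pa)\notin S_{p,y}$. Between consecutive integers we interpolate
linearly. To the right of $q+1$ we continue with a ray of slope $-p-y/(2q)$.
The curve meets $[A]\times[B]$ exactly in $S_{p,y}$, and it has $O(q)$
breakpoints.

Compare two curves. At an integer $a\leq q+1$, their heights before raising
differ by the integer $(y-y')-(p-p')a$. Raising changes the difference by at
most $\frac12$, so it preserves the sign whenever this integer is nonzero.

If $p<p'$, the integer is strictly increasing in $a$. It is negative for
$a\leq-q$ and positive at $q+1$, and it vanishes for at most one $a$. So the
curves meet exactly once to the left of $q+1$, and cross there. From $q+1$
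on, $\Gamma_{p,y}$ is higher and has the larger slope, so they do not meet
again.

If $p=p'$ and $y>y'$, then $\Gamma_{p,y}$ is strictly higher up to $q+1$ and
has the smaller slope afterwards. Again the curves cross exactly once.
\end{proof}

\end{document}
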